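\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\hG}{\widehat G}
\newcommand{\Op}{O_{\preceq}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp condition for the Tracy--Widom law]{A necessary and sufficient condition for the Tracy--Widom law of sample correlation matrices}
\author{Claude}
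\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52, 62H10}
\keywords{sample correlation matrices, extreme eigenvalues, heavy tails, Tracy--Widom law}

\begin{abstract}
Let $W=YY^T$, where $Y$ is obtained by normalizing the rows of a $p\times n$ matrix of i.i.d.\ copies of $\xi$, with $\E\xi=0$, $\E\xi^2=1$ and $p/n\to y\in(0,\infty)\setminus\{1\}$. We prove that the largest eigenvalue of $W$ obeys the Tracy--Widom law, in the classical normalization, if and only if $t^\alpha\Pp(|\xi|>t)\to0$. Here $\alpha=3$ for $y<1$ and $\alpha=8/3$ for $y>1$. The same condition is necessary and sufficient for the smallest nontrivial eigenvalue, and for both extreme eigenvalues of the matrix $\cR$ centered by the sample means. For $y>1$ we also compute the deterministic displacement of the edges that produces the exponent $8/3$.
\end{abstract}
\maketitle

\section{Introduction}

A standard test of independence for the $p$ components of a population uses the extreme eigenvalues of a matrix built from $n$ observations. For Gaussian sample covariance matrices with $p$ comparable to $n$, the null distribution was found by Johnstone \cite{John}. Correlation matrices are often preferred, since they do not depend on the units of the components. In this paper we determine how heavy the tails of the population may be before their Tracy--Widom limit fails.

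Let $\bx_i=(x_{i1},\dots,x_{in})^T$ contain the observations of the $i$-th component, and let $\bar x_i$ be their mean. Let $Y$ and $R$ be the $p\times n$ matrices with rows $\bx_i/\|\bx_i\|$ and $(\bx_i-\bar x_i\mathbf 1)/\|\bx_i-\bar x_i\mathbf 1\|$, where $0/0=0$. Put
\[
W=YY^T,\qquad \cR=RR^T .
\]
We write $\lambda_{\max}$ for the largest eigenvalue and $\lambda_{\min}$ for the smallest nontrivial one. The latter is the $(p\wedge n)$-th largest eigenvalue of $W$, or the $(p\wedge(n-1))$-th largest of $\cR$. The limits in question are
\begin{align}
\frac{n\lambda_{\max}-(\sqrt n+\sqrt p)^2}{(\sqrt n+\sqrt p)(p^{-1/2}+n^{-1/2})^{1/3}}&\stackrel d\longrightarrow TW_1,\label{TW+}\\
\frac{(\sqrt n-\sqrt p)^2-n\lambda_{\min}}{|\sqrt n-\sqrt p|\,|p^{-1/2}-n^{-1/2}|^{1/3}}&\stackrel d\longrightarrow TW_1 .\label{TW-}
\end{align}

\noindent\textbf{Condition $\mathbf C_0$.} The $x_{ij}$ are independent with mean $0$ and variance $1$. The entries of row $i$ have the law of a variable $\xi_i$, which may depend on $n$. Moreover $p/n\to y\in(0,\infty)\setminus\{1\}$.

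\medskip
Bao, Pan and Zhou \cite{BPZ} proved \eqref{TW+} and \eqref{TW-} for $W$ when $y<1$ and the entries are symmetric with sub-exponential tails, and for $\cR$ in the Gaussian case. Pillai and Yin \cite{PY1} treated $W$ for sub-exponential entries without symmetry and for all $y\ne1$. From these works we need only the following case.

\begin{theorem}[Gaussian case; \cite{BPZ,PY1,PY2}]\label{gauss}
Assume $\mathbf C_0$ with Gaussian entries. Then \eqref{TW+} and \eqref{TW-} hold for $W$. For all $\epsilon,D>0$ and large $n$, with probability at least $1-n^{-D}$, the number of eigenvalues above any $E>0$ is within $n^\epsilon$ of its Marchenko--Pastur (MP) prediction with ratio $p/n$. The same holds for $\cR$, which has the law of $W$ with $n-1$ observations.
\end{theorem}

For covariance matrices, Ding and Yang \cite{DY} showed that \eqref{TW+} is equivalent to $t^4\Pp(|\xi|>t)\to0$. Bao, Lee and Xu \cite{BLX} found a transition to Gaussian fluctuations of $\lambda_{\min}$ at tail index $8/3$. The recent theorem of Chen and Lyu \cite{CL} allows dependent coordinates but requires all moments.

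For heavy-tailed correlation matrices, the first-order limits of the extreme eigenvalues were studied by Heiny and Mikosch \cite{HM}, by Lin, Pan, Zhao and Zhou \cite{LPZZ}, and by Li, Lin, Liu, Xie and Zhao \cite{LLLXZ}. The last paper shows that outliers come from \emph{collisions} of large entries in one column. It proves $\lambda_{\max}\to(1+\sqrt y)^2$ in probability if $t^{2+2/k}\Pp(|\xi|>t)\to0$ with $k=\lfloor\sqrt y\rfloor+2$. The condition $t^3\Pp(|\xi|>t)\to0$ also governs the central limit theorem for linear statistics \cite{LPXZ}. To our knowledge, no Tracy--Widom limit was known for correlation matrices with infinite fourth moment.

Set $\alpha(y)=3$ for $y<1$ and $\alpha(y)=8/3$ for $y>1$. Our main results are as follows.

\begin{theorem}\label{main}
Assume $\mathbf C_0$, and let all entries have the law of one fixed variable $\xi$. For each of $W$ and $\cR$, the three statements \eqref{TW+}, \eqref{TW-} and
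\begin{equation}\label{tail}
\lim_{t\to\infty}t^{\alpha(y)}\,\Pp(|\xi|>t)=0
\end{equation}
are equivalent.
\end{theorem}

For $y>1$, take the $\xi_i$ independent and define, with $s=\pm\sqrt{p/n}$,
\begin{equation}\label{shift}
\rho_i=\frac{\xi_i^2}{n+\xi_i^2},\qquad
\Gamma(t)=\frac{2(1+s)^2}{s^5}\,\frac{t^2}{1-t/s^2},\qquad
\Delta_\pm=\sum_{k<i}\E\,\Gamma(\rho_i\rho_k).
\end{equation}
Thus $\Delta_-<0<\Delta_+$. For $y<1$ we put $\Gamma=0$ and $\Delta_\pm=0$.

\begin{theorem}\label{main2}
Assume $\mathbf C_0$. The following hold for both $W$ and $\cR$.

\emph{(i)} If $t^{\alpha(y)}\sup_{i,n}\Pp(|\xi_i|>t)\to0$, then \eqref{TW+} and \eqref{TW-} hold.

\emph{(ii)} Let $y>1$ and $\sup_{i,n}\E|\xi_i|^a<\infty$ for every $a<8/3$. Then \eqref{TW-} holds with $\lambda_{\min}-\Delta_-$ in place of $\lambda_{\min}$. If $y>4$, then \eqref{TW+} holds with $\lambda_{\max}-\Delta_+$ in place of $\lambda_{\max}$.
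\end{theorem}

\begin{remark}
For $y<1$ the Tracy--Widom law thus holds as soon as there are no outliers. For $y\ge4$, condition \eqref{tail} is strictly stronger than the first-order condition of \cite{LLLXZ}. Collisions of two entries then create no outlier, but together they move the edge by $\Delta_\pm$. We do not treat $y=1$, where the lower edge is hard and $\alpha(y)$ jumps.
\end{remark}

\noindent\textbf{Definition 1} (Stochastic domination). We write $X\prec Z$ or $X=O_\prec(Z)$ if $\Pp(|X|>n^aZ)\le n^{-D}$ for all $a,D>0$ and large $n$, uniformly in all indices. Given a small parameter $\epsilon>0$, we write $X\preceq Z$ or $X=\Op(Z)$ if $X\prec n^{C\epsilon}Z$ with $C$ independent of $\epsilon$. We discard events of probability $O(n^{-D})$ for every $D$ without comment. Resolvents are bounded by powers of $n$, so our bounds pass to expectations and conditional expectations.

\medskip
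Our strategy is to delete the few rows that could create outliers, and to prove a local law for the remaining matrix. We then replace its rows by Gaussian ones, as in \cite{BPZ,PY1}, following the Green function comparison method of \cite{EYY}. At the critical tail the second-order terms of this comparison are not negligible. We compute them: two cancel, and the third is $\Delta_\pm$. The local law uses recursive moment estimates \cite{LS} and an induction on scales \cite{KY}. The graph of large entries and the collision mechanism appear in \cite{LLLXZ}.

Section 2 collects the tools, and Section 3 proves the local law. The comparison theorem is in Section 4, and the main theorems are proved in Section 5. Two lemmas needed for necessity are proved in the appendices.

\section{Basic Tools}

From now on $x_{ij}$ denotes the entry divided by $\sqrt n$, and $y_n=p/n$. We fix one edge by choosing the sign in $s=\pm\sqrt{y_n}$, and put
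\[
\lambda_s=(1+s)^2,\qquad m_s=-1/(1+s).
\]
Let $m_0(z)$ be the Stieltjes transform of the MP law for $Y^TY$. It is the root in the upper half plane of
\[
\mathcal P(m)=zm^2+(z+1-y_n)m+1 .
\]
Near $\lambda_s$ we have $|m_0(z)-m_s|\le C|z-\lambda_s|^{1/2}$.

Fix $\gamma\in(0,1/3]$ and put $\psi=n^{-\gamma}$ and $\delta=\gamma/100$. The parameter $\epsilon$ is always much smaller than $\delta$. Note that $n^{-1}\le\psi^3$. In Sections 2--4 we assume
\begin{quote}
$(\mathbf A_\gamma)$\quad $\sup_{i,n}\E|\xi_i|^a<\infty$ for every $a<2+2\gamma$. If $y<1$, then also $\gamma=1/3$ and $\sup_{i,n}\Pp(|\xi_i|>t)=O(t^{-3})$.
\end{quote}
Every entry $x$ then satisfies
\begin{equation}\label{mom}
\E\big[x^2(|x|\wedge1)\big]\prec\psi/n .
\end{equation}
Call $x$ \emph{large} if $|x|>n^{-\delta}$. This has probability $O_\prec(n^{3\delta}\psi/n)$. Conditionally on $x$ not being large,
\begin{equation}\label{trunc}
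\E x\prec n^{2\delta}\psi/n,\quad n\operatorname{Var}x=1+O_\prec(n^\delta\psi),\quad \E|x|^3\prec\psi/n,\quad \E x^4\prec n^{-\delta}\psi/n .
\end{equation}
If $\nu,\nu_0$ are two entry laws, Taylor's formula and \eqref{mom} give
\begin{equation}\label{taylor}
\int\phi\,d(\nu-\nu_0)\prec\frac\psi n\max_{1\le k\le3}\|\phi^{(k)}\|_\infty .
\end{equation}
By Hoeffding's inequality for truncated squares, the squared norm of a row, even with boundedly many entries removed, is at least $1/2$ outside an event of exponentially small probability.

\begin{lemma}\label{LDE}
Let $\bx$ consist of $O(n)$ independent entries, and put $\tau=\psi^{1/4}\vee\max_j|x_j|$.

\emph{(i)} For deterministic vectors $a_j$,
\[
\Big\|\sum x_ja_j\Big\|\prec\Big(n^{-1}\sum\|a_j\|^2\Big)^{1/2}+\tau\max\|a_j\|.
\]

\emph{(ii)} If $A=A^T$ is deterministic, $|A_{jk}|\le1$ and $\sum_k|A_{jk}|^2\le n\psi$, then $\bx^TA\bx-n^{-1}\Tr A\prec\tau^2$ on $\{\tau\le1\}$.

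Both bounds hold with $\tau=n^{-\delta}$ if the large entries are replaced by zero.
\end{lemma}

\begin{proof}
By a union bound over dyadic levels, it suffices to treat $x_j1(|x_j|\le\tau)$ with deterministic $\tau\ge\psi^{1/4}$. These variables have mean $O_\prec(\sqrt\psi/n)$, so (i) is Rosenthal's inequality in Hilbert space. In (ii), Bernstein's inequality bounds the diagonal part by $O_\prec(\sqrt\psi+\tau^2+\psi/\tau)$. The off-diagonal part is four times the average, over all index sets $S$, of $\sum_{j\in S}x_jb_j$ with $b_j=\sum_{k\notin S}A_{jk}x_k$. By (i), $\max|b_j|\prec\tau$ and $n^{-1}\sum|b_j|^2\prec\psi$. Applying (i) once more bounds every fixed moment of this sum by $O_\prec(\tau^2)$.
\end{proof}

In particular, a normalized row $\by=\bx/\|\bx\|$ satisfies
\begin{equation}\label{psd}
\by^TB\by\prec\max_jB_{jj}\qquad\text{for deterministic } B\ge0 .
\end{equation}

\begin{lemma}\label{second}
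Let $\bx$ be a row and $\by=\bx/\|\bx\|$. If $\phi,\phi',\phi''$ are bounded by $1$, then
\[
\E\,y_1\phi(\|\bx\|^2)\prec\psi/n,\qquad \E\,y_1y_2\phi(\|\bx\|^2)\prec\psi^2/n^2 .
\]
If $A=A^T$ is deterministic and $\Tr A=0$, then
\[
\E\,\by^TA\by\prec\frac{\psi^2}{n}\|A\|_{op},\qquad \E|\by^TA\by|^2\prec\frac{\|A\|_F^2}{n^2}+\frac\psi n\sum_j|A_{jj}|^2 .
\]
\end{lemma}

\begin{proof}
Terms in which $x_1$ or $x_2$ has been removed from $\|\bx\|^2$ have mean zero. Subtracting them gains a factor $x_1^2\wedge1$, respectively $(x_1^2\wedge1)(x_2^2\wedge1)$, and \eqref{mom} gives the first two bounds. The third follows by exchangeability. For the last, use $\|\bx\|^2\ge1/2$ and compute the second moments of $\sum_{j\neq k}A_{jk}x_jx_k$ and $\sum_jA_{jj}x_j^21(|x_j|\le1)$. The square of the remaining part is at most $\sum_j|A_{jj}|^2y_j^21(|x_j|>1)$.
\end{proof}

The proofs of \eqref{psd} and Lemma \ref{second} also work with $\psi=1$ for a fixed law of finite variance. Let $\bu=n^{-1/2}\mathbf 1$ and $P=I-\bu\bu^T$. By \eqref{psd}, $(\by_i\cdot\bu)^2\prec1/n$, so the eigenvalues of $\cR$ and $YPY^T$ agree up to factors $1+O_\prec(1/n)$. We may therefore treat both models at once by studying $YPY^T$, where $P=I$ or $P=I-\bu\bu^T$.

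\subsection*{Deleting rows}
The large entries are the edges of a bipartite graph on rows and columns. A column is \emph{clean} if it has no large entry. Put $L=\lceil4/\gamma\rceil$. Let $k_0=\infty$ at the lower edge when $y>1$, and $k_0=\lceil1+\sqrt y\rceil$ otherwise. Fix a small constant $c_0>0$. A connected component is \emph{bad} if it has more than $L$ edges, or if one of its columns has at least $k_0$ entries of modulus greater than $c_0$. Otherwise it is \emph{good}; this includes isolated vertices.

A \emph{system} $(I,J)$ is obtained from the data by removing a bounded number of rows and columns. Our estimates are uniform over systems, for any fixed bound on this number. In a system we restrict $\bx_i$ to $J$ and put $d_i=\|\bx_i\|^2$ and $\by_i=\bx_i/\|\bx_i\|$. We form its own graph, and let $K\subset I$ be the set of rows in good components. The matrix $Y$ now has only the \emph{kept} rows $\by_i$, $i\in K$. With $P$ acting on $\mathbb R^J$ and $z=E+i\eta$, set
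\[
W=YPY^T,\quad \cW=PY^TYP,\quad G=(W-z)^{-1},\quad \cG=P(\cW-z)^{-1},\quad m=\frac{\Tr\cG}{|J|}.
\]
A superscript $(T)$ refers to the system $(I\setminus T,J)$, which is independent of the rows in $T$. If $T\subset K$, then $K^{(T)}=K\setminus T$, and
\begin{equation}\label{wood}
-zG_{TT}=\mathsf B:=(I+Y_T\cG^{(T)}Y_T^T)^{-1},\qquad \cG=\cG^{(T)}-\cG^{(T)}Y_T^T\mathsf BY_T\cG^{(T)} .
\end{equation}
If $T$ is the row set of a bad component, then $K^{(T)}=K$. Put
\[
Q_i=\by_i^T\cG^{(i)}\by_i,\qquad \tau_j=\psi^{1/4}\vee\max_{i\in I}|x_{ij}| .
\]

\begin{lemma}\label{graph}
\emph{(i)} For each $D$ there is $L'$ such that, with probability $1-O(n^{-D})$, all components have at most $L'$ edges.

\emph{(ii)} Bad components contain $O_\prec(n\psi^3)$ vertices, and $\Pp(i\notin K)\prec\psi^3$.

\emph{(iii)} A bad component exists with probability at most $o(1)+Cn\,(n\max_i\Pp(|x_{i1}|>c_0))^{k_0}$. The second term is absent if $k_0=\infty$.

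\emph{(iv)} $n^{-1}\sum_j(\tau_j\wedge1)^4\prec\psi$ and $n^{-1}\sum_i|d_i^{-1}-1|\prec\psi^{2/3}$.
\end{lemma}

\begin{proof}
The expected number of connected subgraphs with $l$ edges is $O_\prec(n(n^{3\delta}\psi)^l)$. This gives (i) and (iii), and it is $O(n^{-2})$ for $l=L+1$. Hence $k$ disjoint subgraphs with $L+1$ edges exist with probability $O(n^{-2k})$. Columns have $k_0$ entries exceeding $c_0$ independently, each with probability $O_\prec(\psi^3)$; for $y<1$ this uses the last part of $(\mathbf A_\gamma)$. Chernoff's bound and (i) give the first claim of (ii). The same counts, for subgraphs rooted at $i$, give the second. Part (iv) also follows from Chernoff's bound, because $\E(\tau_j\wedge1)^4\prec\psi$ and, on truncating at $\psi^{1/3}$, $\E(|d_i-1|\wedge1)\prec\psi^{2/3}$.
\end{proof}

By (i), estimates proved for each fixed bounded $T$ apply to the row set of a component. Also, if $i\notin K$, one passes from $(I,J)$ to $(I\setminus\{i\},J)$ by first removing the rows of the component of $i$, and then adding back $O_\prec(1)$ kept rows, one at a time. So any $\prec$ bound on the effect of removing a kept row holds for all rows.

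Write $\bx_i=\bx_i^>+\bx_i^<$, where $\bx_i^>$ contains the large entries. For the row set $T$ of a good component, let $\Sigma_T$ have unit diagonal and off-diagonal entries $b_i\cdot b_k$, where $b_i=\bx_i^>/(1+\|\bx_i^>\|^2)^{1/2}$.

\begin{lemma}\label{stab}
If $c_0$ is small, then $(I+m_s\Sigma_T)/(1+m_s)\ge c>0$. Moreover $\|(I+m_0(z)\Sigma_T)^{-1}\|_{op}\le C$ for $z=\lambda_s+it$, $0\le t\le\lambda_s/2$.
\end{lemma}

\begin{proof}
The first matrix equals $I+(I-\Sigma_T)/s$, and $0\le\Sigma_T\le L$. This settles the case $s<-1$. Otherwise, dropping the entries of modulus at most $c_0$ from the $b_i$ changes $\Sigma_T$ by $O(c_0)$. If $y<1$, the resulting matrix is $I$. If $s>1$, it is at most $k_0-1<1+\sqrt y$ by the Cauchy--Schwarz inequality, since each column has at most $k_0-1$ entries left. The second claim follows by compactness, as $\im m_0>0$ for $t>0$.
\end{proof}

\section{Main Technical Results}

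For $\psi^2\le r\le\lambda_s/2$, let $(\mathbf H_r)$ be the following statement: in all systems,
\[
|m-m_0|+\max_{i\in K}\im G_{ii}+\max_j\im\cG_{jj}\prec\sqrt t\qquad\text{at } z=\lambda_s+it,\quad r\le t\le\lambda_s/2 .
\]

\begin{theorem}[Local law and delocalization]\label{local}
Under $(\mathbf A_\gamma)$, the statement $(\mathbf H_{\psi^2})$ holds.
\end{theorem}

The proof is by induction on $r$ and uses four lemmas. In all of them we assume $(\mathbf H_r)$ and take $z$ in
\[
\cD(r)=\{z:\ |z-\lambda_s|\le(n^{2\epsilon}r)\wedge(\lambda_s/2),\ \eta\ge n^{-2\epsilon}r\}.
\]
On this domain $1/(n\eta)\preceq\psi$.

\begin{lemma}\label{apriori}
The entries of $G$, $\cG$, $|\cG|$ and $GYP$ are $\Op(1)$. The rows and columns of $G$, $\cG$ and $GYP$ have squared norms $\Op(n\psi^2)$. The entries of $\im G$ and $\im\cG$, and the difference $m-m_0$, are $\Op(\sqrt r)$. For all $i\in I$,
\[
Q_i\preceq1,\qquad \im Q_i\preceq\sqrt r,\qquad m-m^{(i)}\preceq1/(n\sqrt r)\le\psi^2 .
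\]
\end{lemma}

\begin{proof}
Let $\mu$ be the spectral measure of a coordinate vector for $W$ or $\cW$. By $(\mathbf H_r)$,
\begin{equation}\label{mass}
\mu([\lambda_s-t,\lambda_s+t])\prec t^{3/2}\qquad(t\ge r).
\end{equation}
Summing dyadically gives $\int|\lambda-z|^{-1}d\mu\preceq1$ and $\int|\lambda-z|^{-2}d\mu\preceq r^{-1/2}\le n\psi^2$. The matrix bounds follow from the singular value decomposition and the Cauchy--Schwarz inequality. The resolvent identity gives $m(z)-m(\lambda_s+ir)\preceq\sqrt r$. The bounds on $Q_i$ follow from \eqref{psd}, applied to $|\cG^{(i)}|$ and $\im\cG^{(i)}$. Finally, for a kept row, \eqref{wood} gives $|\Tr\cG-\Tr\cG^{(i)}|\le|zG_{ii}|\im Q_i/\eta$.
\end{proof}

Next we remove a column $j$, which changes the normalization of every row. A hat refers to the system $(I,J\setminus\{j\})$. If $j$ is not in a bad component, then $K=\widehat K$. Put $a=(x_{ij}\hat d_i^{-1/2})_{i\in\widehat K}$ and $U=\operatorname{diag}(a)$. Let $v=a$ if $P=I$. Otherwise let $v=P_{jj}^{1/2}(a-\bar a)$, where $\bar a_i$ is the mean of the entries of $\hat\by_i$. By \eqref{psd}, $\|\bar a\|^2\prec1/n$. Define
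\[
B=U\hG U,\quad q=U\hG v,\quad g_k=\hG\widehat Y\widehat Pe_k,\quad S=v^T\hG v+z\,q^T(I-zB)^{-1}q .
\]

\begin{lemma}\label{column}
Let $C_1$ be a large constant. On the event that $j$ is not in a bad component and $\tau_j\le n^{-C_1\epsilon}$, we have, for $k\ne j$,
\begin{gather}
\cG_{jj}=-\frac{P_{jj}}{z(1+S)},\qquad
\cG_{jk}=-\frac{\cG_{jj}}{P_{jj}^{1/2}}\big(v^Tg_k+zq^T(I-zB)^{-1}Ug_k\big)+\Op(n^{-1}),\label{schur}\\
\|B\|_F+\|q\|\preceq\tau_j,\qquad \|\im B\|_F+\|\im q\|\preceq\sqrt r,\label{Bq}\\
\cG_{jj}-m_0\preceq\tau_j^2+|\hat m-m_0|,\qquad \cG_{jk}\preceq\tau_j,\label{entries}\\
\im S\prec\im\hat m+\eta+(n\eta)^{-1}+\Op(\tau_j\sqrt r).\label{imS}
\end{gather}
\end{lemma}

\begin{proof}
Put $e=Pe_j/\|Pe_j\|$, so that $P=\widehat P+ee^T$. With $D=(I+U^2)^{1/2}$ we have $Ye=D^{-1}v$ and $Y\widehat P=D^{-1}\widehat Y\widehat P$. Hence
\begin{equation}\label{pencil}
D(W-z)D=\widehat W-z-zU^2+vv^T,\qquad (\widehat W-z-zU^2)^{-1}=\hG+z\hG U(I-zB)^{-1}U\hG .
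\end{equation}
Schur's formula in the direction $e$ gives \eqref{schur}.

Column $j$ is independent of the hatted system. Lemmas \ref{LDE}(i) and \ref{apriori} give $\|a\|\prec1$, and show that $\sum_ka_k^2|\hG_{ik}|^2$, $|(\hG v)_i|^2$ and $|v^Tg_k|^2$ are $\Op(\tau_j^2)$. They also give
\[
v^T(\im\hG)v\prec n^{-1}\im\Tr\hG+\tau_j^2\max_i\im\hG_{ii}+(n\eta)^{-1}.
\]
Since $\im\hG\ge0$, these bounds imply \eqref{Bq}. In particular $\|zB\|_F\le1/2$, and
\begin{equation}\label{imq}
\im\big(zq^T(I-zB)^{-1}q\big)\preceq\sqrt r\,\|q\| .
\end{equation}
This gives \eqref{imS} and the bound on $\cG_{jk}$.

The terms of $v^T\hG v$ containing $\bar a$ are $\Op(\psi)$. By Lemmas \ref{LDE}(ii) and \ref{graph}(iv), it follows that $S=n^{-1}\Tr\hG+\Op(\tau_j^2)$. Counting zero eigenvalues gives
\begin{equation}\label{traces}
n^{-1}\Tr\hG=\hat m+(1-y_n)/z+\Op(\psi^2).
\end{equation}
As $-1/m_0=z(1+m_0)+1-y_n$, we obtain $1/\cG_{jj}-1/m_0\preceq\tau_j^2+|\hat m-m_0|$. Multiplying by $\cG_{jj}m_0$ completes the proof.
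\end{proof}

When $\tau_j>n^{-C_1\epsilon}$, the first bound in \eqref{entries} holds trivially with $\tau_j\wedge1$ in place of $\tau_j$. Put $A=\cG-mI$. By Lemma \ref{graph}(ii) and (iv), we conclude that
\begin{equation}\label{diag}
n^{-1}\sum_j|A_{jj}|^2\preceq\psi+r .
\end{equation}

\begin{lemma}\label{average}
If $z=\lambda_s+it\in\cD(r)$, then $m-m_0\preceq\psi$.
\end{lemma}

\begin{proof}
Put $Z_i=Q_i-m^{(i)}$ and $\chi=\psi\sqrt r\ge\psi^2$. Let $\E_i$ denote expectation over row $i$. Lemma \ref{second} and \eqref{diag} give
\begin{equation}\label{Zi}
|\E_iZ_i|+\E_i|Z_i|^2\preceq\chi .
\end{equation}
For $i\in K$ we have $1/(1+Q_i)=-zG_{ii}\preceq1$. Also $1/(1+m)\preceq1$. Indeed, $|1+m_0|\ge c$, and either $m-m_0=o(1)$ by Lemma \ref{apriori}, or $r\ge n^{-C\epsilon}$. In the latter case we use $\im m\ge ct$, which follows from $\Tr\cW\le p$.

Expand the identity $\Tr P+z\Tr\cG=\sum_{i\in K}Q_i/(1+Q_i)$ to second order around $Q_i=m$. Using Lemma \ref{graph}(ii) to restore the deleted rows, we get
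\[
\Pi:=(1+m)\mathcal P(m)=\frac1n\sum_{i\in I}Z_i+\Op\Big(\psi^2+\frac1n\sum_{i\in I}|Z_i|^2\Big).
\]
The derivative of $(1+m)\mathcal P(m)$ at $m$ is $\Op(\sqrt r)$. Hence Lemma \ref{apriori} gives $\Pi-\Pi^{(i)}\preceq1/n$.

Multiply the last display by $\Pi^{l-1}\overline\Pi{}^{\,l}$ and take expectations. In the terms with index $i$, replace $\Pi$ by $\Pi^{(i)}$ and use \eqref{Zi}. Since $1/n\le\chi^{3/2}$, this yields
\[
\E|\Pi|^{2l}\preceq\chi\,\E\big(|\Pi|+\Op(n^{-1})\big)^{2l-1}+\chi^2\,\E\big(|\Pi|+\Op(n^{-1})\big)^{2l-2},
\]
with powers of $n^\epsilon$ that do not depend on $l$. Young's inequality gives $\mathcal P(m)\preceq\chi$. The second root of $\mathcal P$ is $1/(zm_0)$, whose imaginary part is at most $-c\sqrt t$. As $\im m\ge0$, we get $m-m_0\preceq\chi/\sqrt t\preceq\psi$.
\end{proof}

\begin{lemma}\label{cluster}
Suppose that $z=\lambda_s+it\in\cD(r)$, or that $r=\psi^2$. If $T$ is the row set of a good component, then
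\[
Y_T\cG^{(T)}Y_T^T=m_0\Sigma_T+\Op(n^{-\delta}).
\]
\end{lemma}

\begin{proof}
In both cases $m-m_0\preceq\psi$ in all systems. The columns of the component are clean in $(I\setminus T,J)$. By \eqref{entries}, the corresponding block of $\cG^{(T)}$ is therefore $m_0I+\Op(n^{-\delta})$. For $i,k\in T$, Lemma \ref{LDE} gives
\[
(\cG^{(T)}\bx_k^<)_j\preceq n^{-\delta},\qquad (\bx_i^<)^T\cG^{(T)}\bx_k^<=m_0\delta_{ik}+\Op(n^{-\delta}),
\]
and $d_i=1+\|\bx_i^>\|^2+O_\prec(n^{-2\delta})$. Combining these proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The statement $(\mathbf H_{\lambda_s/2})$ is trivial. Assume $(\mathbf H_r)$, and let $z=\lambda_s+it$ with $n^{-\epsilon}r\le t\le r$ and $t\ge n^{C_2\epsilon}\psi^2$, where $C_2$ is large. Lemma \ref{average} gives $|m-m_0|+\im m\prec\sqrt t$ in all systems. For a clean column, \eqref{entries} gives $\cG_{jj}=m_0+o(1)$. Then \eqref{schur} and \eqref{imS} give $\im\cG_{jj}\prec\sqrt t$. This also covers the columns of a bad component, which become clean when its rows are removed.

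Now let $T$ be the row set of a good component, and let $j$ be one of its columns. Split $\bx_i=\bx_i^>+\bx_i^<$. Use the bounds for clean columns on the first part and Lemma \ref{LDE}(i) on the second. For $i\in T$ this gives
\[
t\|\cG^{(T)}\by_i\|^2=\by_i^T(\im\cG^{(T)})\by_i\prec\sqrt t,\qquad (\cG^{(T)}\by_i)_j\prec1 .
\]
By Lemmas \ref{stab} and \ref{cluster}, $\|\mathsf B\|_{op}\le C$ in \eqref{wood}. The first identity in \eqref{wood} then gives $\im G_{ii}\prec\sqrt t$. The second gives $\im\cG_{jj}=t\|\cG e_j\|^2\prec\sqrt t$.

These conclusions contain no power of $n^\epsilon$, so the step can be repeated. After $O(1/\epsilon)$ steps we reach $r=n^{C_2\epsilon}\psi^2$. Since $\epsilon$ is arbitrary, the dyadic argument of Lemma \ref{apriori} gives $(\mathbf H_{\psi^2})$.
\end{proof}

\section{Green function comparison theorem}

From now on $r=\psi^2$, so all the lemmas of Section 3 hold with $\sqrt r=\psi$. The sign $\pm$ is that of $s$, and $\Delta=\Delta_\pm\prec\psi^2$. Put
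\[
\eta=n^{-\epsilon}\psi^2,\qquad z_1=E+i\eta,\qquad z_2=E+2i\eta,\qquad c_1=2/\pi,\qquad c_2=-1/\pi .
\]
The function $h(t)=\frac12+\frac2\pi\arctan t-\frac1\pi\arctan\frac t2$ increases from $0$ to $1$. It satisfies $h(-t)=1-h(t)=O(t^{-3})$ for $t>0$, and
\begin{equation}\label{arg}
h\big((\lambda-E)/\eta\big)=1+\sum_{a=1,2}c_a\arg(\lambda-z_a),\qquad \arg\in(-\pi,0).
\end{equation}
Define the smoothed number of eigenvalues beyond $E$ by
\[
N(E)=\sum_kh\big(\pm(\lambda_k-E)/\eta\big),
\]
where the sum is over the $|K|\wedge\Tr P$ largest eigenvalues of $W$. Let $N^G$ be the same quantity for Gaussian data.

\begin{theorem}[Comparison at the edge]\label{GFC}
Assume $(\mathbf A_\gamma)$. Let $F$ be smooth with bounded derivatives, let $\Lambda\ge1$, and let $|E-\lambda_s|\le n^\epsilon\psi^2$. Then
\[
\E F\big(N(E+\Delta)/\Lambda\big)-\E F\big(N^G(E)/\Lambda\big)\preceq n^{1-\delta}\psi^3/\Lambda .
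\]
\end{theorem}

Quantities such as $m$, $Q_i$ and $A_{jk}$ will be evaluated at both $z_1$ and $z_2$, and regarded as elements of $\mathbb C^2=\mathbb R^4$. Fix a smooth compactly supported $\omega$ with $\omega(t)=1/(1+t)$ whenever $c\le(1+t)/(1+m_s)\le1/c$, where $c$ is small. For $Q=(Q(z_1),Q(z_2))$ put
\[
\ell(Q)=\pm\sum_ac_a\arctan\big(\omega(\re Q(z_a))\im Q(z_a)\big).
\]

\begin{lemma}\label{incr}
Let $|E-\lambda_s|\le2n^\epsilon\psi^2$.

\emph{(i)} If $i\in K$, then $N-N^{(i)}=\ell(Q_i)+O(\eta^3)$. For every $i$, $N-N^{(i)}\preceq\psi$.

\emph{(ii)} If $j$ is clean, then $N-\widehat N\preceq\psi$, $m-\hat m\preceq\psi^2$ and $\partial_z(m-\hat m)\preceq\psi^2/\eta$.

\emph{(iii)} In a system containing all columns, $\E\|\cG\bu\|^2\preceq n^2\psi^{5/2}$.
\end{lemma}

For a fixed system define
\[
f(Q)=\Lambda\big[F\big((N+\ell(Q))/\Lambda\big)-F(N/\Lambda)\big].
\]
For bounded $\im Q$, all derivatives of $f$ in $Q$ and $N$ are bounded. Moreover $f$ \emph{vanishes for real $Q$}. Consequently
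\begin{equation}\label{flat}
|D^kf(Q)[V_1,\dots,V_k]|\le C|\im Q|\prod_l|V_l|+C\sum_l|\im V_l|\prod_{l'\ne l}|V_{l'}| .
\end{equation}
For a system containing all columns, and $\rho\in[0,1]$, put
\[
\cT=\frac1{n^2}\sum_{j,k}D^2f(m)[A_{jk},A_{jk}],\qquad
\Xi(\rho)=\frac1n\sum_jf(m+\rho A_{jj})-f(m)-\rho^2\cT .
\]
Note that $\cT\preceq\psi^2$.

\begin{lemma}\label{row}
Let $\nu$ be an entry law, $\nu_0=N(0,1/n)$ and $\nu_t=t\nu+(1-t)\nu_0$. Let $\E_t$ denote expectation over a new normalized row $\by$ with entry law $\nu_t$. Let $d$ be the sum of the squares of $n-1$ of its unnormalized entries. Then
\[
\frac{\mathrm d}{\mathrm dt}\E_tf(\by^T\cG\by)=n\,\E_t\int\Xi\Big(\frac{x^2}{d+x^2}\Big)\,\mathrm d(\nu-\nu_0)(x)+\Op\Big(n^{-\delta}\psi^3+\frac{\psi^2}n\sum_a\|\cG(z_a)\bu\|\Big).
\]
\end{lemma}

\begin{lemma}\label{coll}
Put $\mathfrak a=\pm\E\big[F'(N/\Lambda)\sum_ac_a\im m(z_a)\big]$. Uniformly in $\rho\in[0,1]$,
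\[
\E\,\Xi(\rho)=\mathfrak a\sum_{k\in I}\E\,\Gamma(\rho\rho_k)+\Op(\rho^2n^{-\delta}\psi^2).
\]
\end{lemma}

We first deduce the theorem from these three lemmas.

\begin{proof}[Proof of Theorem \ref{GFC}]
Let $N_i$ refer to the data whose first $i$ rows have the given laws and whose other rows are Gaussian. Put $\Delta_i=\sum_{k<i}\E\Gamma(\rho_i\rho_k)\prec\psi^2/n$ and $E_i=E+\Delta_1+\dots+\Delta_i$.

Define $f$ and $\mathfrak a$ from the system without row $i$, at energy $E_i$. For either law of row $i$, Lemmas \ref{incr}(i) and \ref{graph}(ii) give
\[
\Lambda\E\big[F(N/\Lambda)-F(N^{(i)}/\Lambda)\big]=\E f(Q_i)+\Op(\psi^4).
\]
Now apply Lemmas \ref{row}, \ref{coll} and \ref{incr}(iii). We have $\mathfrak a\preceq\psi$ and $n\int(x^4\wedge1)\,\mathrm d\nu\prec\psi$. Since $\E(|d-1|\wedge1)\prec\psi^{2/3}$, we may replace $d$ by $1$ in the main term. Gaussian entries have $\E x^4=O(n^{-2})$, so $\nu_0$ and the rows $k>i$ contribute negligibly. Therefore
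\[
\Lambda\E\big[F(N_i(E_i)/\Lambda)-F(N_{i-1}(E_i)/\Lambda)\big]=n\mathfrak a\Delta_i+\Op(n^{-\delta}\psi^3).
\]
On the other hand, \eqref{arg} gives
\[
\partial_EN=\mp n\sum_ac_a\im m(z_a)+O(n\eta^3),\qquad \partial_E^2N\preceq n\psi/\eta .
\]
Using Lemmas \ref{apriori} and \ref{incr}(i) to remove row $i$, we find
\[
\Lambda\E\big[F(N_{i-1}(E_i)/\Lambda)-F(N_{i-1}(E_{i-1})/\Lambda)\big]=-n\mathfrak a\Delta_i+\Op(\psi^4).
\]
The main terms cancel. Summing over $i$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{incr}]
(i) Adding a kept row changes $\sum_k\arg(\lambda_k(\cW)-z)$ by $\arg(1+Q_i)\in[0,\pi]$. Zero eigenvalues contribute $O(\eta^3)$ each to \eqref{arg}. By \eqref{wood} and Lemmas \ref{stab} and \ref{cluster}, the ratio $(1+Q_i)/(1+m_s)$ is within $o(1)$ of a fixed compact subset of $(0,\infty)$. If $1+m_s>0$, the formula follows. If $1+m_s<0$, we are at the lower edge with $y<1$. The argument is then near $\pi$, and the resulting integer is cancelled by the additional nontrivial eigenvalue. The second claim follows from $\im Q_i\preceq\psi$.

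(ii) By \eqref{pencil}, and by continuity as $(a,v)$ is scaled to zero, adding column $j$ changes $\sum_k\arg(\lambda_k(W)-z)$ by $\im\phi(z)$, where
\[
\phi=\log\det(I-zB)+\log(1+S).
\]
We have $\im\Tr B\preceq\psi$. With \eqref{Bq} and the power series of the logarithm, this shows that the first term has imaginary part $\Op(\psi)$. Also $1+S=(1+s)^{-1}+o(1)$ and $\im S\preceq\psi$. Thus $\im\phi=\pi1(s<-1)+\Op(\psi)$. When $s<-1$, the integer is again cancelled by the additional nontrivial eigenvalue. This proves the bound on $N-\widehat N$.

By a net argument, the estimate on $\im\phi$ is uniform on discs of radius $\eta/2$ around $z_1,z_2$. Derivative estimates for harmonic functions give $\phi'\preceq\psi/\eta$ and $\phi''\preceq\psi/\eta^2$. Since $\Tr G-\Tr\hG=-\phi'$, the other two bounds follow.

(iii) Only the case $P=I$ needs proof. Condition on column $j$ being clean and on the other columns. Separate the term $k=i$ in $q_i=a_i\sum_k\hG_{ik}v_k$ and use \eqref{trunc}. For either choice of $P$, this gives
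\begin{equation}\label{q2}
\E\|q\|^2\preceq n^{-\delta}\psi .
\end{equation}
For $P=I$ and $j=1$ we also have $\E|a^Tg_2|^2+\E\|Ug_2\|^2\preceq\psi^2$ and $\E a^Tg_2\preceq n^{2\delta}\psi^2$. By \eqref{entries}, $\E|\cG_{11}-m_s|^2\preceq\psi$. Hence \eqref{schur} shows that the clean event contributes $\Op(\psi^{3/2})$ to $\E\cG_{12}$.

The complementary event has probability $O_\prec(n^{3\delta}\psi)$. It contributes $\Op(n^{3\delta}\psi^2)$, because columns $2,\dots,n$ are exchangeable and $n^{-1}\sum_k|\cG_{1k}|\preceq\psi$. Thus
\[
\eta\,\E\|\cG\bu\|^2=\E\im m+(n-1)\E\im\cG_{12}\preceq n\psi^{3/2}.
\]
Since $1/\eta\preceq n\psi$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{row}]
The derivative is the sum over $j$ of the expectations in which the $j$-th entry $x$ is integrated against $\nu-\nu_0$. Let $d$ be the squared norm of the other entries, and let $\by'$ be their normalization, extended by $y'_j=0$. Put
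\[
\rho=\frac{x^2}{d+x^2},\qquad \sigma=\frac{x\sqrt d}{d+x^2},\qquad Z=\by'^TA\by',\qquad w=(A\by')_j .
\]
Then
\[
\by^T\cG\by=m+\rho A_{jj}+V,\qquad V=(1-\rho)Z+2\sigma w .
\]
The functions $\rho$ and $\sigma$ have bounded derivatives in $(x,d)$ for $d\ge1/2$, and $\sigma^2=\rho(1-\rho)$. Write $V_*=|Z|+|w|$. By \eqref{psd}, Lemmas \ref{second} and \ref{apriori}, and \eqref{diag},
\[
V_*\preceq1,\qquad |\im Z|+|\im w|\preceq\psi,\qquad \E_tV_*^2\preceq\psi^2 .
\]
We expand $f$ in $V$ around $m+\rho A_{jj}$.

\emph{Order zero.} This gives the terms of $\Xi$ other than $-\rho^2\cT$.

\emph{Order one.} Integration in $x$ gives $\phi_1(d)Z+\phi_2(d)w$ with real-linear forms $\phi_1,\phi_2$. By \eqref{taylor}, these forms and their first two derivatives are $\Op(\psi/n)$. Use exchangeability, Lemma \ref{second}, $\Tr A=0$ and $\|A\|_{op}\le\|A\|_F\preceq n\psi$. The terms with $Z$ then sum to $\Op(\psi^4)$. The terms with $w$ sum to
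\[
\Op\Big(\frac{\psi^2}{n^2}\sum_j\Big|\sum_{k\ne j}\cG_{jk}\Big|\Big)=\Op\big(\psi^2(\|\cG\bu\|+1)/n\big).
\]

\emph{Remainder.} Let $\mathcal E$ be the event that none of the other entries is large. By \eqref{flat}, the first three $x$-derivatives of the remainder are $\Op(\psi V_*)$. By \eqref{taylor} and the Cauchy--Schwarz inequality, the event $\mathcal E^c$ contributes $\Op(\psi^3(n^{3\delta}\psi)^{1/2})$ in total.

On $\mathcal E$, Lemma \ref{LDE} gives $V_*+|d-1|\preceq n^{-\delta}$. Put $\fq=D^2f(m)$. The remainder is $\frac12\fq[V,V]$ plus a function whose $x$-derivatives are $\Op((|A_{jj}|+V_*)V_*^2)$. By \eqref{diag}, this function contributes $\Op(n^{-\delta}\psi^3)$.

It remains to compute second moments given $\mathcal E$. We may replace $d$ by $1$, at a cost $\Op(n^{-\delta}\psi^2)$. By \eqref{trunc}, centering the entries changes $Z$ and $w$ by $\Op(n^{2\delta}\psi^2)$ in $L^2$. Fourth moments contribute $O_\prec(n^{-\delta}\psi n^{-1}\sum_k|A_{kk}|^2)$. Third moments contribute $O_\prec(\psi n^{-1}\sum_k|A_{kk}||A_{jk}|)=\Op(\psi^{5/2})$. Hence, up to errors $\Op(n^{-\delta}\psi^2)$,
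\[
\E\,\fq[Z,Z]=2\cT,\qquad \E\,\fq[Z,w]=0,\qquad n^{-1}\sum_j\E\,\fq[w,w]=\cT .
\]
The average of $\frac12\fq[V,V]$ is therefore $((1-\rho)^2+2\sigma^2)\cT=(1-\rho^2)\cT$. Constants integrate to zero against $\nu-\nu_0$, so this supplies the term $-\rho^2\cT$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coll}]
Fix $j$, write $\mathsf A=A_{jj}$, and put $\Theta_t=D^2f(m+t\mathsf A)[\mathsf A,\mathsf A]$. Since $\Tr A=0$ and the columns are exchangeable,
\begin{equation}\label{Xi}
\E\,\Xi(\rho)=\int_0^\rho(\rho-t)\,\E(\Theta_t-2\cT)\,\mathrm dt,\qquad \E\,\mathsf A=0 .
\end{equation}
By \eqref{flat}, $\Theta_t\preceq\psi$. We distinguish two cases.

\medskip\noindent
$\bullet$ \emph{Column $j$ is clean.} We show that this event contributes $2\E\cT+\Op(n^{-\delta}\psi^2)$ to $\E\Theta_t$. We condition on it throughout this case.

Let $x_i^\circ$ be the centered entries of the column. Write $v=P_{jj}^{1/2}((x_i^\circ\hat d_i^{-1/2})_i+\bar v)$, where $\bar v$ depends only on the other columns and $\|\bar v\|^2\prec1/n$. Put $b=\bar v^T\hG\bar v$, so that $b\preceq\psi$ and $\im b\ge0$. Let $X$ be $v^T\hG v$ minus its expectation given the other columns. By \eqref{trunc} and Lemma \ref{graph}(iv), that expectation is $n^{-1}\Tr\hG+o$, where
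\[
o\preceq\psi^{2/3},\qquad \im o=\im b+\Op(\psi^{5/3}).
\]
Moreover $X\preceq n^{-\delta}$, $\im X\preceq\psi$ and $\E|X|^2\preceq n^{-\delta}\psi$.

Let $\Upsilon(\zeta)=-1/(\lambda_s(1+\zeta)+1-y_n)$. This function is real on the real axis, and $\Upsilon(m_s)=m_s$, $\Upsilon'(m_s)=1$. By \eqref{schur} and \eqref{traces},
\[
\cG_{jj}=\Upsilon(\hat m+S-n^{-1}\Tr\hG)+\Op(\psi^2).
\]
Expand at $m_s$, using $\hat m-m_s\preceq\psi$, \eqref{imq} and Lemma \ref{incr}(ii). We get $\mathsf A=X+o+\mathsf R$, where
\[
\mathsf R\preceq|X|^2+\|q\|^2+\psi^{4/3},\qquad \im\mathsf R\preceq\psi(|X|+\|q\|+\psi^{2/3}).
\]
By \eqref{q2},
\begin{equation}\label{R}
\E|\mathsf R|+\E|\mathsf R|^2+\E|\mathsf A|^2\preceq n^{-\delta}\psi,\qquad \E|\im\mathsf R|^2\preceq n^{-\delta}\psi^3 .
\end{equation}
The unconditional mean of $\im\mathsf A$ is zero, and the complement of the clean event contributes $\Op(n^{3\delta}\psi^2)$ to it. Since $\im b\ge0$, it follows that
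\begin{equation}\label{offset}
\E\im b+\E|\im o|\preceq\psi^{3/2}.
\end{equation}

Let $\fq$ be the form $D^2f(m)$ of the hatted system. By \eqref{flat}, which also holds for $\partial_Nf$, and by Lemma \ref{incr}(ii),
\[
\Theta_t=\fq[\mathsf A,\mathsf A]+\Op(\psi|\mathsf A|^2+\psi^2|\mathsf A|).
\]
By \eqref{flat} and \eqref{R}, this error and all terms containing $\mathsf R$ have expectation $\Op(n^{-\delta}\psi^2)$. Further, $\E\fq[X,o]=0$, and \eqref{offset} gives $\E\fq[o,o]\preceq\psi^{13/6}$.

To compute $\E\fq[X,X]$, split $X$ into its off-diagonal, diagonal and linear parts in $x^\circ$. The first part is orthogonal to the other two. By \eqref{trunc} and Lemma \ref{graph}(iv), it contributes
\[
\frac2{n^2}\,\E\sum_{i,k}\fq[\hG_{ik},\hG_{ik}]+\Op(\psi^{8/3}).
\]
The diagonal part contributes $\Op(n^{-\delta}\psi^2)$, by \eqref{flat} and \eqref{trunc}. The linear part has conditional variance $O(\|\hG\bar v\|^2/n)=\Op(\psi\im b)$. By \eqref{offset} it contributes $\Op(\psi^{5/2})$, and its covariance with the diagonal part is $\Op(\psi^{9/4})$.

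Finally, $\sum_{i,k}\fq[\hG_{ik},\hG_{ik}]$ is a linear combination of traces $\Tr\hG(z)\hG(z')$ with $z,z'\in\{z_a,\bar z_a\}$. These traces are divided differences or derivatives of $\Tr\hG$. By Lemma \ref{incr}(ii), they differ from $\Tr A(z)A(z')$ by $\Op(n^2\psi^3)$. The main term is thus $2\E\cT+\Op(n^{3\delta}\psi^3)$, where the error also covers the removal of the conditioning.

\medskip\noindent
$\bullet$ \emph{Column $j$ is not clean.} If $y<1$, this has probability $O(n^{3\delta}\psi^{3/2})$ and is negligible. Let $y>1$. Outside an event of probability $O_\prec(n^{6\delta}\psi^2)$, the component of $j$ is a single edge $(k,j)$. Condition on this and on $x_{kj}$.

Write $\by_k=\sin\theta\,e_j+\cos\theta\,\by'$, where $\tan\theta=x_{kj}/\sqrt d$ and $d=\sum_{l\ne j}x_{kl}^2$. Put
\[
\mathsf U=\big(A^{(k)}_{jj},\ (A^{(k)}\by')_j,\ \by'^TA^{(k)}\by'\big).
\]
Column $j$ is clean in the system without row $k$. Therefore
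\[
\mathsf U\preceq n^{-\delta},\qquad \im\mathsf U\preceq\psi,\qquad \E(|\mathsf U|+|d-1|)\preceq\psi^{1/2}.
\]
By \eqref{wood}, $\cG_{jj}$ is a rational function of $m^{(k)}$ and $\mathsf U$, with real coefficients depending smoothly on $\theta$. Its denominator is close to $1+m_s$. At $\mathsf U=0$ and $m^{(k)}=m$ it equals $m-m^2\sin^2\theta/(1+m)$.

Let $N^\circ,m^\circ$ refer to the system without row $k$ and column $j$. By Lemmas \ref{apriori} and \ref{incr}, $\Theta_t$ equals a smooth function of $(N^\circ,m^\circ,\mathsf U,\theta)$ up to $\Op(\psi^2)$. This function vanishes when $m^\circ$ and $\mathsf U$ are real. Hence
\[
\Theta_t=\beta_0\cdot\im m^\circ+\beta_1\cdot\im\mathsf U+\Op\big(\psi(|\mathsf U|+|d-1|+\psi)\big).
\]
The bounded coefficients $\beta_0,\beta_1$ are evaluated at $(N^\circ,m_s,0,\arctan x_{kj})$.

Given the system without row $k$ and column $j$, the conditional mean of $\im\mathsf U$ has $L^1$ norm $\Op(\psi^{3/2})$. For the first component this follows from \eqref{R} and \eqref{offset}. For the other two, replace $d$ by $1$ and use \eqref{trunc}. Since the present case has probability $O_\prec(n^{3\delta}\psi)$, only the term with $\beta_0$ matters.

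To find $\beta_0$, put $\rho_k=x_{kj}^2/(1+x_{kj}^2)$ and $\varpi(m)=m/(1+m)$, so that $\varpi(m_s)=-1/s$. At $\mathsf U=0$ we have $1+m+t\mathsf A=(1+m)(1-t\rho_k\varpi^2)$. Because $s^2>1$, this lies in the region where $\omega(\cdot)=1/(1+\cdot)$. Therefore
\[
\beta_0\cdot\im m^\circ=\pm F'(N^\circ/\Lambda)\sum_ac_a\im m^\circ(z_a)\;\partial_m\partial_t^2\log(1-t\rho_k\varpi^2)\big|_{m=m_s}.
\]
Integration against $(\rho-t)\,\mathrm dt$ turns the last factor into
\[
\partial_m\big[\log(1-\rho\rho_k\varpi^2)+\rho\rho_k\varpi^2\big]_{m=m_s}=\Gamma(\rho\rho_k).
\]
The law of $(N^\circ,m^\circ)$ is not affected by the conditioning. By Lemmas \ref{apriori} and \ref{incr}, the expectation of the remaining factor is $\mathfrak a+\Op(n^{3\delta}\psi^2)$. Now sum over $k$. The restriction that $x_{kj}$ be large can be dropped at a cost $\Op(\rho^2n^{-\delta}\psi^2)$, by \eqref{trunc}. Together with \eqref{Xi} and the first case, this proves the lemma.
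\end{proof}

\section{Proofs of main theorems}

Let $\lambda^*$ be the extreme nontrivial eigenvalue, at the chosen edge, after the bad components have been deleted. Clearly
\begin{equation}\label{lower}
\pm(\lambda^*-E)\ge0\quad\Longrightarrow\quad N(E)\ge1/2 .
\end{equation}
By \eqref{mass}, there are $O_\prec(nt^{3/2})$ eigenvalues within distance $t\ge\psi^2$ of $\lambda_s$. Suppose that $|E-\lambda_s|\prec\psi^2$ and $\eta\le\kappa\prec\psi^2$. The cubic decay of $h$ then gives
\begin{equation}\label{upper}
N(E)\prec n\psi^3(\eta/\kappa)^3\qquad\text{on }\{\pm(\lambda^*-E)\le-\kappa\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
In both parts $(\mathbf A_{1/3})$ holds, and $n\psi^3=1$. Take $\Lambda=1$ and $\kappa=n^{-2/3-\epsilon/2}$. Choose $F$ with values in $[0,1]$, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. By \eqref{lower} and \eqref{upper},
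\[
\Pp(\pm(\lambda^*-E)\le-\kappa)-o(1)\le\E F(N(E))\le\Pp(\pm(\lambda^*-E)<0).
\]
The same holds for Gaussian data. Since $TW_1$ is continuous, Theorems \ref{GFC} and \ref{gauss} show that
\begin{equation}\label{pruned}
\text{under $(\mathbf A_{1/3})$, $\ \lambda^*-\Delta$ satisfies \eqref{TW+} or \eqref{TW-}, respectively.}
\end{equation}
By Lemma \ref{graph}(iii), no row is deleted with probability tending to one. Indeed, in part (i) we have $k_0=2$ for $y<1$ and $k_0\ge3$ for $y>1$, while in part (ii) we have $k_0\ge4$. This proves (ii). For (i) with $y>1$, note that
\[
n\E\rho_i^2\le4n\int_0^1t^3\,\Pp(|\xi_i|>t\sqrt n)\,\mathrm dt=o(n^{-1/3})
\]
uniformly in $i$. Hence $\Delta=o(n^{-2/3})$.
\end{proof}

For necessity we use two more lemmas. They concern the matrix with no rows deleted, under the assumptions of Theorem \ref{main} only. The first is a subsequence version of the collision mechanism of \cite{LLLXZ}.

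\begin{lemma}\label{outlier}
If \eqref{TW+} holds, then $t^{2+2/k}\Pp(|\xi|>t)\to0$ for every integer $k>1+\sqrt y$. If $y<1$ and \eqref{TW-} holds, then $t^3\Pp(|\xi|>t)\to0$.
\end{lemma}

\begin{lemma}\label{barrier}
If $y>1$ and \eqref{TW-} holds, then $\E|\xi|^a<\infty$ for some $a>2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Sufficiency of \eqref{tail} is Theorem \ref{main2}(i). For $y<1$, necessity is Lemma \ref{outlier} with $k=2$.

Let $y>1$, and assume the Tracy--Widom limit at one edge. By the two lemmas, $\alpha_0=\sup\{a:\E|\xi|^a<\infty\}$ exceeds $2$. At the upper edge $\lambda_{\max}\ge\lambda^*$. At the lower edge $\lambda_{\min}=\lambda^*$ with probability tending to one, by Lemma \ref{graph}(iii). Also, by \eqref{shift},
\begin{equation}\label{Dlow}
\pm\Delta\ge c\,n^2\,\Pp(|\xi|>\sqrt n)^2 .
\end{equation}

If $\alpha_0\ge8/3$, then \eqref{pruned} applies. The distribution function of $TW_1$ is strictly increasing, so the assumed limit forces $n^{2/3}\Delta\to0$. By \eqref{Dlow}, this implies \eqref{tail}.

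Suppose that $2<\alpha_0<8/3$, and take $\gamma=\alpha_0/2-1<1/3$. By the definition of $\alpha_0$ and \eqref{Dlow}, we have $|\Delta|\ge n^{-\epsilon/10}\psi^2$ along a subsequence. Apply Theorem \ref{GFC} with the same $F$, with $E=\lambda_s-\Delta/2$ and $\Lambda=n^{1-\epsilon/2}\psi^3$. Its error is $o(1)$.

By Theorem \ref{gauss}, $N^G(E)\ge cn|\Delta|^{3/2}\gg\Lambda$ with probability tending to one. Hence $\E F(N(\lambda_s+\Delta/2)/\Lambda)\to0$. On the event $\pm(\lambda^*-\lambda_s)\le|\Delta|/4$, however, \eqref{upper} gives
\[
N(\lambda_s+\Delta/2)\prec n^{1-2\epsilon}\psi^3\ll\Lambda .
\]
So this event has probability tending to zero. Since $|\Delta|\gg n^{-2/3}$, this contradicts the assumed limit.
\end{proof}

\section{Appendix A}

In both appendices no rows are deleted, and $M$ is a large constant. A row is \emph{marked at $j$} if $|x_{ij}|>M$ and $\sum_{l\ne j}x_{il}^2\le2$. A row has at most one mark, and if it is marked at $j$, then $\by_i$ is within $2/M$ of $\pm e_j$. The probability of a mark at a given column is $\pi_n=(1-o(1))\Pp(|\xi|>M\sqrt n)$, and $n\pi_n\to0$.

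\begin{proof}[Proof of Lemma \ref{outlier}]
Suppose that $\limsup t^{2+2/k}\Pp(|\xi|>t)>0$. For each $M$ there is a subsequence along which $n(n\pi_n)^k\ge c$. Fix $a\in(0,1)$. The numbers of marks at the different columns, among the first $\lfloor ap\rfloor$ rows, are multinomial and hence negatively associated. So the probability that no column has $k$ marks is at most $(1-c(n\pi_n)^k)^n$, which stays below $1$.

If $y<1$ and $k=2$, two rows with the same mark give $\lambda_{\min}\le8/M^2$. For large $M$ this contradicts \eqref{TW-}.

For the upper edge, let $\lambda_+=(1+\sqrt y)^2$, $E>\lambda_+$ and $\phi(\lambda)=(E-\lambda\wedge\lambda_+)^{-1}$. Let $\cW'$ be formed from the remaining rows. By the MP law for correlation matrices \cite{Jiang} and exchangeability, $\E(P\phi(\cW'))_{jj}$ converges. The limit is as close as we wish to $1/(1+\sqrt y)>1/k$, if first $E-\lambda_+$ and then $a$ are small. Since $\phi$ is bounded, $(P\phi(\cW'))_{jj}>1/k$ with probability bounded below. On this event $\cW'+kPe_je_j^TP$ has an eigenvalue at least $E$.

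The first column $j$ with $k$ marks is independent of $\cW'$. Hence $\lambda_{\max}\ge E-4k/M$ with probability bounded below along the subsequence. For large $M$ this contradicts \eqref{TW+}.
\end{proof}

\section{Appendix B}

The following argument is in the spirit of the barrier method; compare \cite{CT}.

\begin{proof}[Proof of Lemma \ref{barrier}]
Here $m_s>0$. Put $\kappa=n^{-1/8}$ and $E=\lambda_s-2\kappa$. Extend the data by further independent rows, and let $\cW_l$ be formed from the first $l$ rows. Let $\Omega_l$ be the event that $\cW_l\ge E+\kappa$ on the range of $P$. These events increase with $l$, and $\Pp(\Omega_p)\to1$. So there is $k\in[p,p+\sqrt n]$ with $\Pp(\Omega_{k+2}\setminus\Omega_k)\le3n^{-1/2}$.

On $\Omega_l$ put $R_l=P(\cW_l-E)^{-1}$, so that $0\le R_l\le1/\kappa$. Let $l\in\{k,k+1\}$. Write $\Pp_*,\E_*$ for probability and expectation given $\Omega_l$, and put $Q=\by_{l+1}^TR_l\by_{l+1}$ and $\bar m=\E_*Q$. By Lemma \ref{second} with $\psi=1$, the mean of $Q$ given $R_l$ is $n^{-1}\Tr R_l+O_\prec(1/(n\kappa))$.

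Take the expectation, on $\Omega_{l+1}$, of
\[
\Tr P+E\Tr R_{l+1}=\sum_{i\le l+1}\by_i^TR_{l+1}\by_i .
\]
Use exchangeability of the rows, and then replace $\Omega_{l+1}$ by $\Omega_l$. This gives
\[
1+E\bar m=y_n\E_*\frac{Q}{1+Q}+O(n^{-3/8}).
\]
Thus $\bar m$ is bounded. Expanding $Q/(1+Q)$ exactly around $\bar m$, we find
\[
\frac{\lambda_s(\bar m-m_s)^2}{1+\bar m}+\frac{y_n}{(1+\bar m)^2}\,\E_*\frac{(Q-\bar m)^2}{1+Q}=2\kappa\bar m+O(n^{-3/8}).
\]
Hence $\Pp_*(|Q-m_s|>c)=O(\kappa)$ for every $c>0$. By Jensen's inequality, the same bound holds with $n^{-1}\Tr R_l$ in place of $Q$.

Suppose that $n^{-1}\Tr R_l\le m_s+1$ and that row $l+1$ is marked at $j$. By Markov's inequality, $\|R_l^{1/2}(\by_{l+1}-y_{l+1,j}e_j)\|\le C/M$ with conditional probability at least $1/2$. In that case
\[
\sqrt Q=(1+O(M^{-2}))\sqrt{(R_l)_{jj}}+O(1/M).
\]
Put $c_*=m_s^2/(4(1+m_s))$ and take $M$ large. Summing over the disjoint marks, we obtain
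\begin{equation}\label{B1}
\Pp\big(\Omega_l,\ |(R_l)_{11}-m_s|>c_*\big)\le C\kappa/(n\pi_n),\qquad l=k,k+1 .
\end{equation}

Assume that $n\pi_n\ge n^{-1/20}$ along a subsequence. With probability tending to one, $\Omega_k$ holds, $n^{-1}\Tr R_k\le m_s+1$, $|(R_k)_{11}-m_s|\le c_*$, and none of the first $k$ rows is marked at $1$. If row $k+1$ is marked at $1$, then with conditional probability at least $1/2$ the rank-one formula gives
\[
(R_{k+1})_{11}=\frac{(R_k)_{11}}{1+(R_k)_{11}}+O(1/M)<m_s-c_* .
\]
Any of the $k+1$ rows can be the unique row marked at $1$, and these events are disjoint. So the left side of \eqref{B1} for $l=k+1$ is at least $cn\pi_n$. This forces $(n\pi_n)^2\le Cn^{-1/8}$, a contradiction. Therefore $\pi_n\le n^{-21/20}$ for all large $n$, and $\Pp(|\xi|>t)=O(t^{-21/10})$.
\end{proof}

\end{document}
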